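\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{df}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\PP{\mathbf{P}}
\def\EE{\mathbb{E}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\Gal{\mathrm{Gal}}
\def\Tr{\mathrm{Tr}}
\def\Sym{\mathrm{Sym}}
\def\Re{\mathrm{Re}}
\def\p{\mathfrak{p}}
\def\n{\mathfrak{n}}
\def\cP{\mathcal{P}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cT{\mathcal{T}}
\def\cN{\mathcal{N}}
\def\cZ{\mathcal{Z}}
\def\eps{\varepsilon}
\def\wh{\widehat}

\begin{document}

\title{From Artin's conjecture to modularity for all $S_5$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

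Let $L/F$ be a finite Galois extension of number fields, and let
$$\rho:\Gal(L/F)\rightarrow \GL_n(\C)$$
be irreducible. Call $\rho$ \emph{modular} if there is a cuspidal $\pi$ for $\GL(n)/F$ whose Satake parameters are the Frobenius eigenvalues of $\rho$ at all but finitely many places. One then has $L(\pi,s)=L(\rho,s)$ \cite[Proposition~4.1]{Ram}. Langlands predicted that every $\rho$ is modular. For $n=2$ this is known when the image is solvable \cite{La,Tu}, and when $F$ is totally real and $\rho$ is totally odd \cite{KW,PS}. Calegari~\cite{Ca} treated $S_5$-extensions of $\Q$ in which complex conjugation is a double transposition, under a condition at $5$ that \cite{PS} has since made unnecessary. He showed that the representations of dimensions $4$ and $6$ are modular. He also showed that those of dimension $5$ agree with a cusp form at a set of primes of density one, and are modular if a certain Dedekind zeta function has no zero in $(0,1)$.

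Proofs of the following two statements have recently been announced.

\medskip
\noindent\textbf{Hypothesis (H).} \emph{The completed $L$-function of every non-trivial irreducible Artin representation of a number field is entire, and every Dedekind zeta function satisfies the Riemann hypothesis.}
\medskip

This is contained in Theorem~1.1 of Liu's preprint~\cite{Liu}, which builds on work of OpenAI. Liu also reports an earlier announcement of holomorphy by Alp\"oge and a collaborator, and a proof by Chen. We have not verified these arguments, so we carry (H) as an explicit assumption. All our other inputs are published.

\begin{theorem}\label{main}
Assume \textup{(H)}. Let $F$ be any number field and $L/F$ any Galois extension with group $S_5$. Then every irreducible representation of $\Gal(L/F)$ is modular.
\end{theorem}

There is no condition on the base field, on complex conjugation, or at a finite place. No set of density zero is left over, and the zeta functions involved may vanish at $s=1/2$. Most of the work goes into the following statement.

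\begin{theorem}\label{two}
Assume \textup{(H)}. Then every irreducible two-dimensional Artin representation of every number field is modular.
\end{theorem}

For $F=\Q$, Theorem~\ref{two} follows from the converse theorem \cite[\S12]{JL}; see also Booker~\cite{Bo}. For other fields that theorem asks for twists by Hecke characters of infinite order, as do its refinements \cite{BK,Zh,Unr}. Hypothesis (H) says nothing about such twists. The twists of finite order give the Voronoi formula modulo $c$ only after a sum over the image of the unit group modulo $c$, and our task is to undo this sum.

We take $c$ to be a random product of primes, chosen so that the image of the units has order $|c|^{o(1)}$. Each unit contributes a bilinear form in Kloosterman sums. Writing $c=c'q$ and varying $q$ turns this form into a random walk on $\SL_2$ modulo $c'$, and the walk expands unless the unit is congruent to one of bounded height (\S\ref{large}). The finitely many remaining terms are inner products of Poincar\'e series, from whose level the large sieve removes one prime at a time (\S\ref{small}). It follows that a sequence orthogonal to the coefficients of all automorphic forms is also orthogonal to those of the Artin representation. This gives Theorem~\ref{two}.

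\subsection{Sources}
Moduli for which the units have small image were used by Rohrlich~\cite{Ro}. Our construction of them goes back to Erd\H{o}s~\cite{Er} and Pomerance~\cite{Po}. Proving a converse theorem through sums of Kloosterman sums is an idea of Venkatesh~\cite{Ve}. The expansion method is that of Bourgain--Gamburd~\cite{BG}, in the form given by Varj\'u~\cite{Va}. Shkredov and Pascadi have used $\SL_2$ in related ways to bound bilinear forms in Kloosterman sums. Lemma~\ref{sieve} is Holowinsky's sieve argument~\cite{Ho}. The passage from dimension $2$ to dimensions $4$ and $6$ is Calegari's, as is the use of descent and positivity in dimension $5$. There we add Cohen's idempotent theorem, applied as in the work of Meyer and of Kolountzakis--Lagarias~\cite{KL}.

\section{Some Group Theory}

Let $\rho_4$ be the standard representation of $S_5$, let $\rho_5$ be the irreducible representation of dimension $5$ with trivial determinant, and let $\rho_6=\wedge^2\rho_4$. Up to twist by the sign, these are all the irreducible representations of dimension greater than one.

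\begin{lemma}\label{table}
Let $g\in S_5$ be odd. Let $t\in\SL_5(\C)$ be conjugate to $t^{-1}$, with $t^2$ conjugate to $\rho_5(g^2)$. Then
$$\phi(t,g)=2\big((\Tr\, t)^2-(\Tr\rho_5(g))^2\big)+\big(\Tr\, t-\Tr\rho_5(g)\big)\Tr\rho_4(g)$$
is non-negative, and it vanishes only if $t$ is conjugate to $\rho_5(g)$.
\end{lemma}

\begin{proof}
The eigenvalues of $t$ are $1,x^{\pm1},y^{\pm1}$, where $x$ and $y$ are known up to sign. This leaves the following possibilities, and in each row the trace determines the class of $t$.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$g$ & $\Tr\rho_4$ & $\Tr\rho_5$ & $\Tr\, t$ & $\phi(t,g)$\\
\hline
$(12)$ & $2$ & $1$ & $1,\ 5,\ -3$ & $0,\ 56,\ 8$\\
$(1234)$ & $0$ & $-1$ & $-1,\ 3$ & $0,\ 16$\\
$(12)(345)$ & $-1$ & $1$ & $1,\ 3,\ -1$ & $0,\ 14,\ 2$\\
\hline
\end{tabular}
\end{center}
\end{proof}

For $g_1,g_2,g_3\in\SL_2$, put $x=g_1^{-1}g_2$, $y=g_1^{-1}g_3$ and
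$$\Delta(g_1,g_2,g_3)=\det(xy-yx).$$
Over an algebraically closed field, $\Delta$ vanishes exactly when $x$ and $y$ have a common eigenvector.

\begin{lemma}\label{expand}
For each $\kappa\in(0,1)$ there is a $\delta>0$ with the following property. Let $N$ be squarefree, with all its prime factors sufficiently large. Let $\mu$ be a complex measure on $G=\SL_2(\Z/N\Z)$, of total variation at most $1$, such that
$$\sum_{g_1,g_2,g_3}|\mu(g_1)\mu(g_2)\mu(g_3)|\,\gcd(\Delta(g_1,g_2,g_3),N)^{\kappa}\le N^{\delta}.$$
Then $\|\sigma(\mu)\|\le N^{-\delta}$ for every irreducible unitary representation $\sigma$ of dimension at least $N^{1/2}$.
\end{lemma}

\begin{proof}
Let $w$ be the number of prime factors of $N$. Given a subgroup $G'$, let $n$ be the product of the $p\mid N$ for which $G'$ does not surject onto $\SL_2(\F_p)$. For the other $p$, the group $\mathrm{PSL}_2(\F_p)$ is a composition factor of $G'$, so $[G:G']\le 2^wn^3$. By Dickson's classification, $G'$ has a subgroup of index at most $60^w$ that is triangularizable over $\overline{\F}_p$ for all $p\mid n$. Three elements of one left coset of this subgroup satisfy $n\mid\Delta$. Hence
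$$|\mu|(gG')\le 60^w(N^\delta n^{-\kappa})^{1/3}\le N^{\delta}[G:G']^{-\kappa/9}.$$
Complete $|\mu|$ to a probability measure $\mu_0$ by adding a uniform measure, and put $\mu_l=(\check\mu_0*\mu_0)^{*l}$. Every $\mu_l$ obeys the same bound, up to a factor $2$.

We use two results from \cite[Proposition~14 and Lemma~15]{Va}.
\begin{itemize}
\item For $\kappa'>0$ there is a $\delta'>0$ such that $|AAA|\gg|A|^{1+\delta'}$ whenever $A\subset G$ is symmetric, $|A|<|G|^{1-\kappa'}$, and $|A\cap gG'|<[G:G']^{-\kappa'}|G|^{\delta'}|A|$ for all cosets of proper subgroups.
\item If $D>2$ and $\|\mu_{2l}\|_2>\|\mu_l\|_2/D$, then there is a symmetric $A$ with $|A|\ll D^{O(1)}\|\mu_l\|_2^{-2}$, $|AAA|\ll D^{O(1)}|A|$, and $1_A/|A|\ll D^{O(1)}\mu_{2l}$.
\end{itemize}
Take $D$ to be a small fixed power of $N$, and take $\delta$ small. The coset bound for $G'=1$ shows that such an $A$ has at least $N^{\kappa/9}$ elements. The two statements therefore give $\|\mu_{2l}\|_2\le\|\mu_l\|_2/D$ as long as $\|\mu_l\|_2>|G|^{-0.49}$. So $\|\mu_l\|_2\le|G|^{-0.49}$ for some $l=O_\kappa(1)$. By the Plancherel formula,
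$$N^{1/2}\|\sigma(\mu)\|^{4l}\le|G|\,\|\mu_l\|_2^2\le N^{3/50}.$$
Decreasing $\delta$ completes the proof.
\end{proof}

\section{Some Primes}

From now on we assume (H). Let $d=[F:\Q]$, let $\cE=\mathcal{O}_F^\times$, and let $h(z)=\sum_v\log^+|z|_v$ be the height on $F$. The parameter $Z$ tends to infinity.

Given a finite set $\cP$ of primes of $F$, let $H$ be the image of $\cE$ in $\prod_{\p\in\cP}(\mathcal{O}_F/\p)^\times$. For $u\in H$ and $z\in\overline F$, let $B(u,z)$ be the set of $\p\in\cP$ such that the congruence $z\equiv u$ fails at some prime of $\overline F$ above $\p$.

\begin{lemma}\label{primes}
There is an $\eta\in(0,1/100)$, depending only on $F$, such that the following holds with $\tau=\eta/100$. For large $Z$ there is a set $\cP$ of $Z^{1-o(1)}$ primes of degree one, with distinct norms in $(Z,2Z]$, for which:
\begin{enumerate}
\item $\log|H|\ll Z^{1/2-\eta}$.
\item If $u\in H$ has order $m$, then $|B(u,1)|\ge Z^{1/2+3\eta/4}\log m$.
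\item If $z\in F\smallsetminus\cE$ and $h(z)\le Z^{1/2-\eta/4}$, then $|B(u,z)|\ge Z^{1-2\tau}$ for all $u\in H$.
\item A unit with trivial image in $H$ is an $m$th power in $\cE$ for every $m\le Z^{\tau/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=Z^{1/2-\eta}$. Suppose that $m\le Z^{\eta}$ and $Z^{1/2-2\eta}<mn\le 2Z^{1/2-2\eta}$. By the Chebotarev theorem under the Riemann hypothesis \cite[\S2]{Se}, there are $\gg_F Z/(\varphi(mn)\log Z)$ primes $p\in(Z,2Z]$ that split completely in $F$ and are $1$ modulo $mn$. If $p-1$ has a prime factor $\ell>y$, then $p-1=mnj\ell$ with $j\le 2Z^{3\eta}$. By the upper bound sieve, the number of such $p$ is
$$\ll\sum_{j\le 2Z^{3\eta}}\frac{Z}{\varphi(mn)\varphi(j)\log^2Z}\ll\frac{\eta Z}{\varphi(mn)\log Z},$$
with absolute constants. For small $\eta$, at least half of the primes survive. Now sum over $n$, noting that each $p$ is counted $Z^{o(1)}$ times. We obtain $Z^{1-o(1)}/m$ completely split primes $p\equiv1\bmod m$ in $(Z,2Z]$ for which $p-1$ has no prime factor greater than $y$.

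Start with one prime of $F$ above each such $p$ for $m=1$. The exponent of $H$ is at most $(2Z)^{\pi(y)}$, which gives (1). As long as some $u$ violates (2), delete $B(u,1)$ from the set. This divides $|H|$ by at least the order of $u$, so only $O(Z^{1-\eta/4})$ primes are ever deleted. The resulting set $\cP$ satisfies (1) and (2). For each $m\le Z^{2\tau}$ it still contains $Z^{1-o(1)}/m$ primes of norm $1$ modulo $m$.

Let $\xi\in F^\times$ be a unit times an element of height at most $Z^{1/2-\eta/4}$. Let $m\in[Z^\tau,Z^{3\tau/2}]$ be a prime power, and suppose that $\xi$ has order at least $Z^{\tau/2}$ in $F^\times/F^{\times m}$. We claim that $\xi\not\equiv1$ at $Z^{1-2\tau}$ or more primes of $\cP$. The group $H^1(F(\mu_m)/F,\mu_m)$ is killed by the number of roots of unity in $F$. So $F(\mu_m,\xi^{1/m})$ has degree $\gg mZ^{\tau/2}$. Its logarithmic root discriminant is $O(Z^{1/2-\eta/4})$. By \cite{Se} again,
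$$O(Z^{1-\tau/2}/m+Z^{1-\eta/4})$$
primes of $\cP$ split completely in it. Every $\p$ with $N\p\equiv1\bmod m$ and $\xi\equiv1\bmod\p$ does split completely, and the claim follows.

For (3) we may assume $z\ne0$. Apply the claim to $z/u$, taking for $m$ a prime in $[Z^\tau,2Z^\tau]$ that does not divide a chosen non-zero valuation of $z$.

For (4), write the unit as $\zeta u_0$, where $\zeta$ is a root of unity and $u_0$ lies in a fixed free complement of the roots of unity. If $\ell^a\le Z^{\tau/2}$, the claim with $m$ a power of $\ell$ shows that $u_0$ is an $\ell^a$th power. So $\zeta$ is an $\ell^a$th power modulo every $\p\in\cP$. If $\ell$ divided the order of $\zeta$, then $\ell^a$ would divide every $N\p-1$. For the largest $a$, this contradicts $|\cP|=Z^{1-o(1)}$. Hence $\zeta=1$.
\end{proof}

Put
$$b=Z^{-1/2-\eta/2},\qquad \omega=b|\cP|=Z^{1/2-\eta/2-o(1)},\qquad \nu_0=\omega Z^{-3\tau}.$$

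\begin{df}
Call $u\in H$ \emph{special} if $|B(u,\eps)|<Z^{1-2\tau}$ for some $\eps\in\cE$ with $h(\eps)\le Z^{1/2-\eta/4}$. In that case put
$$\nu(u)=\min\big(\nu_0,\ h(\eps)+b|B(u,\eps)|\big).$$
Otherwise put $\nu(u)=\nu_0$.
\end{df}

The unit $\eps$ is unique, since two distinct elements of height at most $Z^{1/2}$ are congruent at only $O(Z^{1/2})$ primes.

\begin{lemma}\label{nu}
The function $\nu$ has the following properties.
\begin{enumerate}
\item $\#\{u:\nu(u)\le t\}\ll(1+t)^d\exp(O(tZ^{-\eta/4}))$.
\item The $u$ with $\nu(u)\le Z^\tau$ are the images of the units $\eps$ with $h(\eps)\le Z^\tau$, and for these $\nu(u)=h(\eps)$.
\item If $z\in F$ and $h(z)<\nu(u)/2$, then $b|B(u,z)|\ge\nu(u)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\nu(u)\le t<\nu_0$, then $u/\eps$ has order at most $\exp(tZ^{-\eta/4})$ by Lemma~\ref{primes}(2). Since $H$ has at most $d$ generators, this proves (2), and also (1) for $t<\nu_0$. For larger $t$ use Lemma~\ref{primes}(1).

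If $u$ is not special, (3) follows from the definition and Lemma~\ref{primes}(3). If $u$ is special and $z\ne\eps$, then $|B(u,z)|\ge|\cP|/2$. If $z=\eps$, it follows from the definition of $\nu$.
\end{proof}

\section{A Summation Formula}\label{setup}

Fix $\varrho:G_F\to\GL_2(\C)$ with finite image and projective image $A_5$. Choose a finite set $S$ of places containing those above $2\infty$ and those at which $F/\Q$ or $\varrho$ ramifies. We take $S$ large enough that the ring $R$ of $S$-integers is principal. Put $F_S=\prod_{v\in S}F_v$ and $|x|=\prod_{v\in S}|x|_v$. Let $\psi$ be the standard character of $F_S$, for which $R$ is its own annihilator, and give $F_S/R$ volume one.

A real number $Y>0$ also denotes the element of $F_S^\times$ with archimedean components $Y^{1/d}$ and finite components $1$. For $c\in F_S^\times$, the notation $c\asymp Y$ means that $c/Y$ lies in a fixed compact subset of $F_S^\times$. Every non-zero ideal of $R$ has a generator $c\asymp|c|$, and only $O(1)$ of them. Sums over divisors use one such generator for each ideal. The letter $\Omega$ denotes a product of closed balls about $0$ in $F_S$, which may be enlarged from line to line. A \emph{box of size $Y$} is a translate of $Y\Omega$. The letters $C$ and $\delta$ denote large and small positive constants.

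Let $a(m)$ be the coefficient of $L^S(\varrho,s)$ at $mR$, with $a(0)=0$. It is bounded by the divisor function $d(m)$. Brauer's theorem and the classical zero-free region for Hecke $L$-functions give a constant $\kappa_\varrho>0$ such that
\begin{equation}\label{RS}
\sum_m|a(m)|^2|m|^{-1}U(m/X)\longrightarrow\kappa_\varrho\int U\,d^\times y
\qquad(U\in C_c^\infty(F_S^\times)).
\end{equation}

For $\alpha\in\ell^2(R)$ put $\wh\alpha(x)=\sum\alpha(m)\psi(mx)$. If $\alpha$ is supported in a box of size $Y$, we can write
\begin{equation}\label{smooth}
\wh\alpha=\kappa*\wh\alpha_1,\qquad |\alpha_1|\le2|\alpha|,\quad |\kappa|\ll Y,\quad \operatorname{supp}\kappa\subset Y^{-1}\Omega,
\end{equation}
with $\kappa$ a modulated bump function. It follows that
\begin{equation}\label{sample}
\sum_x|\wh\alpha(x)|^2\ll Y\|\alpha\|^2
\end{equation}
whenever $x$ runs over a subset of $F_S/R$ whose distinct lifts differ by elements of norm $\gg1/Y$.

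\begin{lemma}\label{voronoi}
Let $\Omega_0\subset F_S^\times$ be compact. There exist $V\in C_c^\infty(F_S^\times)$, with $\sum_{\eps\in\cE}V(\eps y)=1$ on $\Omega_0$, and a smooth function $V^\sharp$, with the following property. Put
$$f_X(m)=a(m)|m|^{-1/2}V(m/X).$$
If $r,c\in R$ are coprime, $c\neq 0$, and $\cE\to(R/c)^\times$ factors through $H$, then
$$\sum_{u\in H}\wh f_X\Big(\frac{ur}c\Big)=\chi_\varrho\Big(\frac cX\Big)\sum_{u\in H}\sum_n\frac{a(n)}{|n|^{1/2}}V^\sharp\Big(\frac{nX}{c^2}\Big)\psi\Big(-\frac{\overline{ur}\,n}{c}\Big).$$
Here $\chi_\varrho$ is the $S$-component of $\det\varrho$, and the bar denotes the inverse modulo $c$. The function $V^\sharp$ is invariant under a compact open subgroup at the finite places. It and its invariant derivatives are $\ll_A\prod_v\min(|y|_v^{1/3},|y|_v^{-A})$ for every $A$.
\end{lemma}

\begin{proof}
Let $\Pi_v$ be the tempered representation attached to $\varrho$ at $v$. Write $\mathsf a(y)=\operatorname{diag}(y,1)$, let $\mathsf n(x)$ be the upper unipotent matrix, and let $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For a Whittaker function $W$ of $\otimes\Pi_v$, spherical outside $S$, put
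$$\mathsf f(g)=\sum_{m\in F^\times}W(\mathsf a(m)g).$$
This is left invariant under the upper triangular matrices over $F$.

If $\chi$ has finite order, the completed $L$-function of $\varrho\otimes\chi$ is entire by (H). It is bounded in strips and has the usual functional equation. The Mellin inversion in the proof of \cite[Theorem~11.3]{JL} then shows that the function
$$y\mapsto\mathsf f(\mathsf a(y)g)-\mathsf f(w\mathsf a(y)g)$$
on the group of norm one idele classes is orthogonal to $\chi$. This extends by continuity from $K$-finite to smooth vectors. A character of that group which is trivial on $F_\infty^1$ has finite order. So the function has mean zero on $F^1_\infty$.

Take $g$ to be $\mathsf a(1/X)$ at $S$ and $\mathsf n(-r/c)$ outside $S$. Let $\gamma\in\SL_2(R)$ have bottom row $(c,-r)$. With all matrices now placed at $S$, we find that $\mathsf f$ has the same mean over $y\in F^1_\infty$ at $\mathsf n(r/c)\mathsf a(y/X)$ as at
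$$\gamma\,\mathsf n(r/c)\,\mathsf a(y/X)=\frac{cy}{X}\,\mathsf n(-\bar r/c)\,\mathsf a\big(X/(c^2y)\big)\,w.$$
By the Kirillov model, we may take $W(\mathsf a(y))$ compactly supported and invariant under $\mathcal O_v^\times$ at the finite $v\in S$. We may also arrange that its integral over each $F^1_\infty$-coset meeting $\Omega_0$ is $1$. On both sides, replacing $y$ by $u^{-1}y$ for a unit $u$ has the effect of replacing $r$ by $ur$. Let $W'$ be the integral of the translates of $W$ by $\mathsf a(y)$ over a bounded fundamental domain for $F^1_\infty/\cE$. The formula follows with $V(y)=W'(\mathsf a(y))$ and $V^\sharp(y)=W'(\mathsf a(y)w)$. The bounds are the standard ones for tempered Whittaker functions.
\end{proof}

We now choose the modulus at random. There are three parameters: a power of two $t_0$, a number $K\ge e^{t_0}$, and $Z$. They are taken large \emph{in this order}. Implied constants may depend on $F$, $\varrho$ and $V$, but not on these parameters.

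For each power of two $t$ with $t_0\le t\le Z^{\tau/2}/2$, the primes of $R$ with norm in $(t,2t]$ form a \emph{block}, and each is selected with probability $t^{-3/4}$. The set $\cP$ is the last block, and each of its primes is selected with probability $b$. All choices are independent. Let $c_1\asymp|c_1|$ generate the product of the selected primes. Independently, choose $k\in R$ with probability proportional to $\Phi_0(k/K)$, for a fixed non-negative $\Phi_0\in C_c^\infty(F_S^\times)$. Put
$$c=c_1k,\qquad X=K\,2^{\lfloor\log_2|c_1|\rfloor},$$
so that $c\asymp X$. By Lemma~\ref{primes}(4), the map $\cE\to(R/c)^\times$ factors through $H$. The part of $c$ prime to $\cP$ has norm at most $\exp(Z^\tau)$.

Call $c$ \emph{typical} if its number of prime factors in $\cP$ is within one percent of $\omega$. This fails with probability at most $e^{-\delta\omega}$. We write $\EE$ for expectation restricted to the typical event. On that event $\log X\asymp\omega\log Z$, so $X$ takes $O(\omega\log Z)$ values.

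For each $X$ let $\alpha_X\in\ell^2(R)$ be supported in $X\Omega_0$, with $\|\alpha_X\|\le1$. Define
\begin{align*}
J_{c,u}&=\frac1{|c|}\sideset{}{'}\sum_{r\bmod c}\wh\alpha_X(-r/c)\,\wh f_X(ur/c),\\
T_{c,u}(\alpha,\beta)&=\frac1{|c|}\sum_{rs\equiv u\bmod c}\wh\alpha(r/c)\,\wh\beta(s/c).
\end{align*}
The dash restricts to those $r/c$ whose reduced denominator has norm greater than $X^{1/100}$. By \eqref{sample}, we have $T_{c,u}(\alpha,\beta)\ll\|\alpha\|\|\beta\|$ if $\alpha$ and $\beta$ are supported in boxes of size $|c|$. We call this the trivial bound.

Apply Lemma~\ref{voronoi} to each $r/c$ in lowest terms, and write $e=\gcd(r,c)$. To separate variables in $\chi_\varrho(y)V^\sharp(x/y^2)$ for $y=c/X\asymp1$, insert a cutoff in $y$ and expand in a Fourier series in $y$. Then cut the range of $x=ne^2/X$ into boxes of size $1$. The result is the identity
\begin{equation}\label{identity}
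\sum_{u\in H}\EE J_{c,u}=\sum_{u\in H}\sum_{e}\sum_{j\ge1}\mathbf T(u,e,j),
\end{equation}
where
$$\mathbf T(u,e,j)=\EE\Big[1_{e\mid c}\,1_{|c/e|>X^{1/100}}\,\phi_j(c/X)\,|e|^{-1}\,T_{c/e,u}(\alpha_X,\beta_{j,e,X})\Big].$$
Here the $\phi_j$ are fixed smooth functions bounded by $1$. The sequence $\beta_{j,e,X}$ is supported where $ne^2/X$ lies in a box of size $1$ depending only on $j$, and
\begin{equation}\label{beta}
|\beta_{j,e,X}(n)|\ll \frac{|a(n)|}{j^2|n|^{1/2}}\prod_{v\in S}\min\big(|ne^2/X|_v^{1/3},|ne^2/X|_v^{-1}\big).
\end{equation}
In particular $\|\beta_{j,e,X}\|\ll j^{-2}$.

\section{Large Units}\label{large}

Write $\nu=\nu(u)$. Put $\Xi(u)=\exp(-\nu^{1/6})$ if $\nu<Z^{\tau/2}/2$, and $\Xi(u)=\exp(-\nu/\log^3Z)$ otherwise.

\begin{lemma}\label{Tlarge}
We have
$$\mathbf T(u,e,j)\ll j^{-2}|e|^{-1/2}\min\big(\Pr(e\mid c),\ d(e)\,\Xi(u)\big).$$
\end{lemma}

\begin{proof}
Cut $\alpha_X$ into $O(|e|)$ pieces supported in boxes of size $X/|e|$. The sum of their norms is $O(|e|^{1/2})$, so the trivial bound gives the first estimate.

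For the second we may assume that $\nu$ is large. Fix one of the $d(e)$ factorizations $e=e_1e_2$, and consider the outcomes with $\gcd(e,c_1)=e_1$ and $e_2\mid k$. The probability that $(c_1)=e_1\n$ is at most the probability that $(c_1)=\n$. So, at the cost of a weight bounded by $1$, we may regard $c_1/e_1$ as the product of the selected primes.

\medskip
\noindent\emph{Step 1: a factorization $c/e=c'q$.}
We choose a factor $q$, a finite set $\cZ\subset\overline F^\times$, and a number $\theta$. If $u$ is special, let $\cZ=\{\eps\}$. Except in case (a), $q$ is the product of the selected primes in a set $\cB$.
\begin{itemize}
\item[(a)] If $\nu<t_0$, take $q=k/e_2$ and $\theta=e^{-\nu/4d}$.
\item[(b)] If $t_0\le\nu<Z^{\tau/2}/2$, let $\cB$ be the block with $t\le\nu<2t$, and let $\theta=\exp(-\nu^{1/5})$.
\item[(c)] If $\nu\ge Z^{\tau/2}/2$ and $u$ is special with $h(\eps)\ge b|B(u,\eps)|$, take any $\cB\subset\cP$ with $b|\cB|\sim\nu/\log^2Z$. Let $\theta=e^{-b|\cB|/2}$.
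\item[(d)] If $u$ is special with $h(\eps)<b|B(u,\eps)|$, take $\cB=B(u,\eps)$. Let $n=b|\cB|/2$ and $\theta=Z^{-\eta n/8}$.
\item[(e)] If $u$ is not special, let $n=bZ^{1-3\tau}/4$ and $\theta=Z^{-\eta n/8}$. The sets $\cZ$ and $\cB$ are defined next.
\end{itemize}

In case (e), consider the non-constant irreducible polynomials over $R$ that have degree at most $Z^{4\tau}$, have logarithmic height at most $\omega Z^{4\tau}$, and vanish at $u$ modulo at least $Z^{1-6\tau}$ primes of $\cP$. By taking the resultant, two non-associate ones vanish together at only $O(Z^{1/2})$ primes. So there are $O(Z^{6\tau})$ of them up to associates. Let $\cZ$ consist of $1$ and one root of each.

Every $z\in\cZ$ has $|B(u,z)|\ge Z^{1-2\tau}$. For $z\in F$ this follows from Lemma~\ref{primes}(3) and the fact that $u$ is not special. For $z\notin F$, a prime outside $B(u,z)$ divides the discriminant of the polynomial. Choosing at random, we find $\cB\subset\cP$ with $|\cB|\le2Z^{-\tau}|\cP|$ and $|\cB\cap B(u,z)|\ge Z^{1-3\tau}/2$ for all $z\in\cZ$.

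In cases (b)--(e), discard those $q$ with more than twice the expected number of prime factors. In cases (d) and (e), also discard those with fewer than $n$ prime factors in $B(u,z)$ for some $z\in\cZ$. By Chernoff's inequality and the trivial bound, this costs $O(\Xi(u))$. Let $P_q$ be the probability of $q$, set to zero if $q$ is discarded.

Let $c_0$ be the $\cP$-part of $c'$, and put $N=|c_0|$. Then $R/c_0=\Z/N\Z$, and $c_0$ is independent of $q$. We may assume that $Z^{\omega/2}\le N\le Z^{2\omega}$. Both $|q|$ and $|c'/c_0|$ are then $N^{o(1)}$. Fix $c'\asymp|c'|$ and $X$; given $c'$, there are $O(1+\log\max|q|)$ choices of $X$. We must bound
\begin{equation}\label{form}
\sum_{q\asymp Q}w_q\,T_{c'q,u}(\alpha,\beta),\qquad|w_q|\le P_q,
\end{equation}
where $Q$ is a power of two and $\alpha,\beta$ are supported in boxes of size $Q|c'|$.

\medskip
\noindent\emph{Step 2: the walk.}
For $x\in F_S$ and $i\in R/c'$ put
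$$A_\alpha(x)(i)=|c'|^{-1/2}\,\wh\alpha\big((x+i)/c'\big).$$
Extend this by zero to an element $A_\alpha(x)$ of $\mathcal V=\ell^2(\PP^1(R/c'))$. If $\mathcal F$ is a bounded fundamental domain for $F_S/R$, then $\int_{\mathcal F}\|A_\alpha\|^2=\|\alpha\|^2$.

A \emph{triple} is $(q,r,s)\in R^3$ with $q\asymp Q$, $rs\equiv u\bmod q$ and $r/q,s/q\in\Omega$. To a triple attach the matrix
$$\gamma(z)=\begin{pmatrix}-s&(z-rs)/q\\ q&r\end{pmatrix},$$
of determinant $-z$. The relation $\zeta'=\gamma(z)\zeta$ on $\PP^1$ reads
\begin{equation}\label{edge}
(q\zeta+r)(q\zeta'+s)=z.
\end{equation}
Represent $u$ by a fixed unit, so that $\gamma(u)\in\GL_2(R)$. The congruence $(r+qi)(s+qi')\equiv u\bmod c'q$ is equivalent to $i'=\gamma(u)i$ in $\PP^1(R/c')$. Hence
$$T_{c'q,u}(\alpha,\beta)=\frac1{|q|}\sum_{rs\equiv u\bmod q}\ \sum_iA_\alpha(r/q)(i)\,A_\beta(s/q)(\gamma(u)i).$$
Insert \eqref{smooth} and unfold. Then \eqref{form} becomes the pairing of $A_{\alpha_1}$ with $\cT A_{\beta_1}$, for an integral operator $\cT$ on $L^2(\mathcal F,\mathcal V)$. Its kernel at $(x,x')$ is a linear combination of the operators $\gamma(u)^{-1}$, with coefficients $O(QP_q)$. The triples that occur have $r/q-x$ and $s/q-x'$ in $Q^{-1}\Omega$. Given $q$ and one of $x,x'$, there are $O(1)$ such triples.

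Let $l=\lceil\omega\log Z/\log(1/\theta)\rceil$. A \emph{path} is a sequence of $2l$ triples such that $Q^{-1}\Omega$ contains $r_i/q_i-r_{i+1}/q_{i+1}$ for odd $i$, and $s_i/q_i-s_{i+1}/q_{i+1}$ for even $i$. To a path attach
$$W(z)=\gamma_1(z)\gamma_2(z)^{-1}\cdots\gamma_{2l}(z)^{-1}\in\SL_2.$$
Give the path the mass $(C^lQ)^{-1}\prod P_{q_i}$, with $C$ so large that the total mass is at most $1$. This measure does not depend on $c'$. At every point, the kernel of $(\cT^*\cT)^l$ is a linear combination of the operators $W(u)$, with coefficients at most $(C^lQ)^2$ times the mass.

\medskip
\noindent\emph{Step 3: non-concentration in characteristic zero.}
For three independent paths put $\Delta(z)=\Delta(W_1(z),W_2(z),W_3(z))$. We claim that
\begin{equation}\label{nc}
\operatorname{mass}\{\Delta(z)=0\}\le3Z^{-\omega}\qquad(z\in\cZ).
\end{equation}
Suppose that $\Delta(z)=0$. If $W_1^{-1}W_2$ is scalar, then $W_2\infty=W_1\infty$. Otherwise $W_3\zeta=W_1\zeta$ for one of the at most two fixed points $\zeta$ of $W_1^{-1}W_2$. So it is enough to show, for these $\zeta$ and for $\zeta=\infty$, that each event $W(z)\zeta=\zeta'$ has mass at most $Z^{-\omega}$.

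Form a bipartite graph whose vertices on each side are the pairs $(x,\zeta)$ with $x\in Q^{-1}R\cap\Omega$ and $\zeta\in\PP^1(\overline F)$. There are $O(Q)$ values of $x$. For each triple with $r/q-x$ and $s/q-x'$ in $Q^{-1}\Omega$, join $(x,\zeta)$ to $(x',\gamma(z)\zeta)$ by an edge of weight $P_q$. Every path lifts to a walk in this graph, and all weighted degrees are $O(1)$.

We shall orient the edges so that the total weight entering each vertex is $O(\theta^2)$. Schur's test, applied to each of the two directions, then bounds the adjacency operator by $O(\theta)$. The mass in question is therefore at most $(C\theta)^{2l}\le\theta^l\le Z^{-\omega}$.

In cases (a)--(c), choose an embedding $\overline F\to\C$ with $|\eps|\le e^{-h(\eps)/d}$. One of the two factors in \eqref{edge} is at most $e^{-h(\eps)/2d}$. Orient the edge toward that end. At a given vertex, this confines the reduced fraction $r/q$ (or $s/q$) to a product of balls of volume $O(e^{-h(\eps)/2d}/Q)$. Distinct fractions differ by elements of norm $\gg Q^{-2}$. So the entering weight is
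$$\ll\big(e^{-h(\eps)/2d}Q+1\big)\max P_q.$$
In case (a) we have $Q\ll K$ and $P_q\ll1/K$. In cases (b) and (c) we have $Q\le e^{h(\eps)/2d}$ and $P_q\le\theta^2$. In all three cases the entering weight is $O(\theta^2)$.

In cases (d) and (e), say that $\p\in\cP$ is a \emph{pole} of $\zeta\in\overline F$ if $\zeta$ is non-integral at some prime above $\p$. The points met by our walks have degree at most $2[F(z):F]$ over $F$. Their absolute logarithmic height is $O(l)$ times the sum of $\log Q$ and the height of $z$. In case (d) this is $O(\omega\log Z)$. In case (e) we have $l\ll Z^{3\tau}$, and the degree times the height is $O(\omega Z^{12\tau})$. So we may delete every vertex for which $\zeta\ne\infty$ has more than $Z^{1/2}$ poles.

If one end of an edge has $\zeta=\infty$, orient the edge toward the other end. That end is $-r/q$ or $-s/q$, and so determines the ideal $(q)$. These edges bring weight $O(b^n)$ into each vertex. If both ends are finite, then \eqref{edge} and $rs\equiv u\bmod q$ show that each prime of $B(u,z)$ dividing $q$ is a pole of one of them. Orient the edge toward an end having at least $n/2$ of these primes as poles. These edges bring weight $\ll(bZ^{1/2})^{n/2}=\theta^2$ into each vertex. This proves \eqref{nc}.

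\medskip
\noindent\emph{Step 4: reduction modulo $c_0$.}
Suppose that $\Delta(z)\ne0$ for all $z\in\cZ$. We claim that at most $Z^{1-\tau}$ primes of $\cP$ divide $\Delta(u)$.

If $u$ is special, such a prime lies in $B(u,\eps)$, or divides some $q_i$, or divides the numerator of $\Delta(\eps)$. The last two kinds number $O(l(1+\log Q+h(\eps)))$. This is $O(Z^{2/3})$ in each of the cases (a)--(d); in case (c), note that $h(\eps)\le Z^{\eta/2}\nu$.

In case (e), the product $\Delta(z)\prod(q_iz)^4$ over the three paths is a non-zero polynomial over $R$. It has degree $O(Z^{3\tau})$ and logarithmic height $O(\omega Z^{3\tau})$. If the claim failed, one of its irreducible factors would be among those used to define $\cZ$. This is a contradiction.

Take $\kappa=\tau/2$. For such paths, the expectation of $\gcd(\Delta(u),N)^\kappa$ over $c_0$ is at most $\exp(bZ^{1-\tau}(2Z)^\kappa)\le e^\omega$. By \eqref{nc}, the remaining paths contribute at most $3|\cZ|Z^{-\omega}N^\kappa\le1$ to the sum in Lemma~\ref{expand}. Since $e^\omega=N^{o(1)}$, Markov's inequality shows that the distribution of $W(u)$ modulo $c_0$ satisfies the hypothesis of that lemma for all $Q$, outside an event of probability $Z^{-\delta\omega}$. On that event we use the trivial bound.

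Now
$$\mathcal V=\ell^2\big(\PP^1(R/(c'/c_0))\big)\otimes\bigotimes_{p\mid N}(1\oplus\mathrm{St}_p),$$
where $\mathrm{St}_p$ is irreducible of dimension $p$ and the first factor has dimension $N^{o(1)}$. Let $\mathcal V'$ be the sum of the terms in which the Steinberg factors have total dimension at least $N^{1/2}$. The operator $\cT$ preserves $L^2(\mathcal F,\mathcal V')$ and its complement. Apply Lemma~\ref{expand} to the kernel of $(\cT^*\cT)^l$, taking one matrix coefficient in the first factor at a time. On $L^2(\mathcal F,\mathcal V')$ we obtain
$$\|\cT\|^{2l}\le C^{2l}N^{o(1)-\delta},$$
and hence $\|\cT\|\ll\theta^{\delta'}$ for a fixed $\delta'>0$.

The component of $A_{\beta_1}$ in the complement has squared norm
$$\ll\sum_{\n\mid c_0,\ |\n|>N^{1/2}}\ \sum_{m\in\n}|\beta(m)|^2\ll j^{-4}N^{-1/3},$$
by \eqref{beta} and the divisor bound. Summing over $X$ and over the pieces of $\alpha_X$ completes the proof.
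\end{proof}

We have $\Pr(e\mid c)\ll\sum_{e_1e_2=e}\Pr(e_1\mid c_1)/|e_2|$. Expanding as an Euler product gives
$$\sum_e|e|^{\tau-1/2}d(e)\Pr(e\mid c)^{1-\tau}\ll1.$$
Use $\min(x,y)\le x^{1-\tau}y^\tau$ in Lemma~\ref{Tlarge}, and sum over $u$ by Lemma~\ref{nu}(1). We obtain
\begin{equation}\label{tail}
\sum_{\max(\nu(u),|e|,j)>M}|\mathbf T(u,e,j)|\ll M^{-\tau}+o(1).
\end{equation}

We turn to the left side of \eqref{identity}. Consider the fractions $x\in c^{-1}R/R$ whose reduced denominator has norm at most $X^{1/10}$ and has at least $i$ prime factors in $\cP$. A given such fraction occurs with probability at most $b^i$. Applying \eqref{sample} for each value of $X$ gives
\begin{equation}\label{major}
\EE\ X^{-1}\sum_x|\wh f_X(x)|^2\ll b^i\,\omega\log Z.
\end{equation}

\begin{lemma}\label{Jlarge}
Fix $\tau_0>0$. If $\nu(u)\ge Z^{\tau_0}$, then $\EE J_{c,u}\ll\exp(-\nu(u)/\log^3Z)$.
\end{lemma}

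\begin{proof}
Put $n=\nu/\log^2Z$. Mark each selected prime of $\cP$ independently with probability $n/\omega$. Let $q$ be the product of the marked primes, and write $c=c'q$. At a cost of $e^{-\delta n}$ we may suppose that $q$ has at most $2n$ prime factors.

We replace the dash in $J_{c,u}$ by the condition that at least $n/30$ primes of $q$ do not divide $r$. This also costs $O(e^{-\delta n})$, for the following reason. A denominator of norm at most $X^{1/100}$ has at most $\omega/90$ primes in $\cP$, and one of norm greater than $X^{1/10}$ has at least $\omega/11$. For these $r$, the two conditions agree outside a set of markings of probability $e^{-\delta n}$. The remaining $r$ are negligible by \eqref{major} with $i\geq\omega/200$.

Since $b\omega\le1$, the joint law of $(c',q)$ on the typical event is bounded by a constant times the product of the two marginal laws. Fix $c'$ and $X$, and repeat Step~2 above with $\mathcal V=\ell^2(R/c')$ and $l=1000$. The triples now satisfy $s\equiv ur\bmod q$, together with the new condition on $r$. The map $\gamma(u)$ is replaced by $i\mapsto ui+(ur-s)/q$. So $W$ is translation by $\pm(u\xi-\xi')$, where
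$$\xi=\sum(-1)^ir_i/q_i,\qquad \xi'=\sum(-1)^is_i/q_i.$$

If $\xi=0$, each prime in the denominator of some $r_i/q_i$ divides at least two of the $q_i$. There are then at least $ln/30$ occasions on which a prime of $q_i$ divides an earlier $q_j$. The mass of these paths is $\ll 2^{8l^2n}b^{ln/30}\le Z^{-10n}$.

If $\xi\ne0$, then $\xi$ and $z=\xi'/\xi$ have height $O(n\log Z)$, which is less than $\nu/2$. For $W$ to be trivial modulo $c'$, the modulus $c'$ must avoid every prime of $B(u,z)$ at which $\xi$ is a unit. By Lemma~\ref{nu}(3), this has probability at most $e^{-\nu/4}$.

A non-trivial translation has trace zero on $\mathcal V$. Since $Q\le Z^{3n}$, the expectation of $|c'|^{-1}\Tr(\cT^*\cT)^l$ over $c'$ is $O(Z^{-4n})$ for each $Q$.

The operator $\cT^*\cT$ commutes with translations. It therefore splits into $|c'|$ blocks, each of norm $O(1)$, indexed by the residue classes modulo $c'$ in the support of $f_X$. Let $\varsigma$ be the proportion of blocks of norm greater than $e^{-n}$. Its expectation is $O(e^{ln}Z^{-4n})$. These classes contain $O(\varsigma X)$ points of $X\Omega$. By the fourth moment of the divisor function, they carry $\ll\varsigma^{1/2}(\log X)^C$ of $\|f_X\|^2$. Summing over $Q$ gives $\EE J_{c,u}\ll Z^Ce^{-\delta n}$, which is enough.
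\end{proof}

\section{Small Units}\label{small}

\begin{lemma}\label{sieve}
There is an $\eta_0>0$ with the following property. Let $\cB\subset X\Omega$ be a translate of $Xx\Omega'$, where $\Omega'$ is a fixed product of balls and $x\in F_\infty^\times$ satisfies $\exp(-\sqrt{\log X})\le|x|_v\le1$ for all $v$. If $s\in R\cap X\Omega$ is non-zero, then
$$\sum_{m\in R\cap\cB}|a(m)a(m+s)|\ll X|x|(\log X)^{-\eta_0}.$$
\end{lemma}

\begin{proof}
The mean value $\vartheta$ of $|a(\p)|$ is less than $1$, because $|a(\p)|^2$ is non-constant with mean $1$. The points of $R\cap\cB$ are equidistributed, with a power saving, modulo ideals of norm at most $X^{10\delta}$. Put $y=X^{1/w}$, where $w=\frac{1-\vartheta}{2}\log\log X$.

Suppose that $m$ or $m+s$ has $y$-smooth part of norm greater than $X^\delta$. It then has a $y$-smooth divisor of norm in $(X^\delta,X^\delta y]$. By Rankin's trick, such $m$ form a proportion $O_A((\log X)^{-A})$ of the points of $\cB$, for every $A$. They are negligible by Cauchy--Schwarz, since the inequality $d(m)^4\ll\sum_{\n\mid m,\,|\n|\le X^\delta}d(\n)^C$ bounds the mean of $d(m)^4$ on $\cB$ and $\cB+s$ by a power of $\log X$.

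For the other $m$, the primes of norm greater than $y$ contribute a factor $O(4^w)$. Prescribing the smooth parts of $m$ and $m+s$ puts $m$ in one residue class, and then excludes at most two classes for each prime of norm at most $y$. The upper bound sieve counts these $m$ by $O(X|x|)$ times the product of the local densities. Summing over the smooth parts gives
$$\ll X|x|\,4^w\prod_{|\p|\le y}\Big(1+\frac{2|a(\p)|-2}{|\p|}+\frac{C}{|\p|^2}\Big)\prod_{\p\mid s}\Big(1+\frac C{|\p|}\Big).$$
This is $O(X|x|(\log X)^{\vartheta-1})$.
\end{proof}

\begin{lemma}\label{Jmain}
Uniformly in the choice of the $\alpha_X$,
$$\sum_{u\in H}\EE J_{c,u}=\EE\sum_m\alpha_X(m)a(m)|m|^{-1/2}+o(1).$$
\end{lemma}

\begin{proof}
Take $\tau_0\le\tau$ small in terms of $d$, $\eta$ and $\eta_0$. By Lemmas~\ref{nu} and~\ref{Jlarge}, only the $O(Z^{d\tau_0})$ units $\eps$ with $h(\eps)\le Z^{\tau_0}$ matter. For each of them we may ignore an error $Z^{-\delta}$, provided that $\delta$ is independent of $\tau_0$. Note that $\log X\ge Z^{1/3}$.

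We first remove the dash from $J_{c,\eps}$. By Cauchy--Schwarz it suffices to bound $X^{-1}\sum|\wh f_X(x)|^2$ over the missing fractions $x$. Those whose denominator has a prime factor in $\cP$ are covered by \eqref{major} with $i=1$. Let $c''$ be the part of $c$ prime to $\cP$. The others give at most
$$\frac{|c''|}X\sum_{m\equiv m'\bmod c''}|f_X(m)f_X(m')|\ll(\log X)^{-\eta_0},$$
by Lemma~\ref{sieve}.

Without the dash, $J_{c,\eps}$ is the sum of $\alpha_X(m)f_X(m')$ over the solutions of $m=\eps m'+ic$ with $i\in R$. The terms with $i=0$, summed over $\eps$, give the stated main term. By Cauchy--Schwarz in $m$, the square of the contribution of $i\ne0$, for a fixed $X$, is at most the expectation of
$$\sum_{i,\tilde\imath\ne0}\ \sum_{m\in X\Omega}\big|f_X\big(\eps^{-1}(m-ic)\big)\,f_X\big(\eps^{-1}(m-\tilde\imath\tilde c)\big)\big|.$$
Here $c$ and $\tilde c$ are independent typical moduli with that value of $X$.

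Put $Y=e^{h(\eps)}$. There are $O(Y)$ values of $i$, and $O(1)$ values of $\tilde\imath$ for each. For given $i$, the element $\eps^{-1}(m-ic)$ lies in a set of the kind in Lemma~\ref{sieve}, with $|x|=1/Y$. So the terms with $ic\ne\tilde\imath\tilde c$ total $O((\log X)^{-\eta_0})$. The remaining terms total $O(1)$. They occur only if $c$ and $\tilde c$ share at least $\omega/2$ primes of $\cP$, which has probability at most $e^{-\omega}$. Taking square roots and summing over $X$ finishes the proof.
\end{proof}

For the remaining terms on the right of \eqref{identity}, we need a large sieve that is uniform in the lattice.

\begin{lemma}\label{ls}
Fix a compact subset of $\prod_{v\in S}(F_v^2\smallsetminus0)$. Let $\Lambda\subset F_S^2$ be an $R$-lattice of covolume $1/D\le1$, and let $\mathcal S$ be the set of its primitive vectors in this compact set. Then $|\mathcal S|\ll D$. There is a constant $C_0$ such that, if $D\ge t^{C_0}$, then for all complex numbers $(x_\xi)_{\xi\in\mathcal S}$,
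$$\sum_{t<|\p|\le2t}\Big((|\p|+1)\sum_{\ell\in\PP(\Lambda/\p\Lambda)}\Big|\sum_{\xi\in\ell}x_\xi\Big|^2-\Big|\sum_\xi x_\xi\Big|^2\Big)\ll D\sum_\xi|x_\xi|^2.$$
Each term of the outer sum is non-negative.
\end{lemma}

\begin{proof}
By reduction theory, $\Lambda$ has a basis in which the vectors of $\mathcal S$ have coordinates $(i,j)\in D_1\Omega\times D_2\Omega$, where $D_1D_2\asymp D$ and $D_1\gg D^{1/2}$. Only $O(1)$ of them have $j=0$. The number of non-zero $j$ divisible by $\n$ is $O(D_2/|\n|)$. This gives $|\mathcal S|\ll D$.

By duality it remains to prove
$$\sum_{\xi\in\mathcal S}\Big|\sum_\p g_\p(\xi)\Big|^2\ll D\sum_\p\|g_\p\|^2,$$
where $g_\p$ has mean zero on $\PP(\Lambda/\p\Lambda)$ and $\|g_\p\|^2$ is its mean square. The vectors with $j=0$ give $O(t^2\sum\|g_\p\|^2)$. For $j\ne0$, extend the sum to all $i\in R\cap D_1\Omega$, putting $g_\p(0)=0$. These $i$ are equidistributed modulo $\p\p'$, with an error that is negligible for large $C_0$. The mean of $g_\p(i,j)$ over $i$ is $g_\p(1,0)(1_{\p\mid j}-1/|\p|)$, and its mean square is $O(\|g_\p\|^2(1+|\p|1_{\p\mid j}))$. Summing over $j$ gives
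$$\ll D\sum_\p\|g_\p\|^2+D\Big(\sum_\p\frac{|g_\p(1,0)|}{|\p|}\Big)^2.$$
Since $|g_\p(1,0)|^2\ll|\p|\,\|g_\p\|^2$ and $\sum1/|\p|\ll1$, this is enough.
\end{proof}

Put $G=\SL_2(F_S)$, $\Gamma=\SL_2(R)$, $\Gamma_\infty=\mathsf n(R)$ and $\mathsf d=\operatorname{diag}(X^{-1/2},X^{1/2})$. For $\varphi\in C_c^\infty(G)$ define
$$\Theta(g)=X\int_{F_S}\wh\alpha(x)\,\varphi(\mathsf d^{-1}\mathsf n(-x)g)\,dx,\qquad
P_\varphi\alpha(g)=\frac1X\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Theta(\gamma g).$$
Then $\int_{\Gamma_\infty\backslash G}|\Theta|^2\ll X\|\alpha\|^2$. On the support of $\Theta$, the bottom row divided by $X^{1/2}$ lies in a compact set as in Lemma~\ref{ls}. Hence $\|P_\varphi\alpha\|\ll\|\alpha\|$ in $L^2(\Gamma\backslash G)$.

\begin{lemma}\label{Tsmall}
Given $\epsilon>0$, there are a finite set of $\varphi$ and a constant $C$ such that, for $t_0$, $K$ and $Z$ successively large enough, and for all choices of the $\alpha_X$,
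$$\Big|\EE\sum_m\alpha_X(m)a(m)|m|^{-1/2}\Big|\le\epsilon+C\sum_\varphi\EE\|P_\varphi\alpha_X\|.$$
\end{lemma}

\begin{proof}
By \eqref{identity}, \eqref{tail} and Lemma~\ref{Jmain}, it suffices to treat a single $\mathbf T(u,e,j)$ with $\nu(u),|e|,j\le M$, where $M$ depends on $\epsilon$. Constants may now depend on $M$. Here $u$ is the image of one of finitely many units, which we absorb into $\beta$. If $t_0>M$, then $e\mid c$ means $e\mid k$. For fixed $c_1$, the average over $k$ therefore has the shape
\begin{equation}\label{kuz}
\frac{|c_1|}{X^2}\sum_{c\in c_1R}\Phi(c/X)\sum_{rs\equiv1\bmod c}\wh\alpha_X(r/c)\,\wh\beta(s/c).
\end{equation}
Here $\beta$ is supported in $X\Omega$ and has norm $O(1)$. The function $\Phi$ lies in a fixed bounded equicontinuous family with a common compact support in $F_S^\times$.

By the trivial bound, two changes can be made with arbitrarily small error. We may take $\Phi$ from a finite set of smooth functions. We may also convolve $\wh\alpha_X$ and $\wh\beta$ with $X\kappa(Xx)$, for a fixed smooth approximate identity $\kappa$.

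Define $\varphi_0\in C_c^\infty(G)$, supported in the big cell, by
$$\varphi_0\Big(\mathsf n(x)\begin{pmatrix}0&-1/y\\y&0\end{pmatrix}\mathsf n(x')\Big)=\kappa(x)\Phi(y)\kappa(x').$$
By the Bruhat decomposition, \eqref{kuz} becomes
$$|c_1|\sum_{\gamma\in\Gamma_0(c_1)}\iint_{(F_S/R)^2}\wh\alpha_X(x)\,\wh\beta(-x')\,\varphi_0\big(\mathsf d^{-1}\mathsf n(-x)\gamma\,\mathsf n(x')\mathsf d\big)\,dx\,dx'.$$
By the Dixmier--Malliavin theorem, $\varphi_0$ is a finite sum of functions $g\mapsto\int\varphi(gg')\varphi'(g')dg'$ with $\varphi,\varphi'\in C_c^\infty(G)$. Each of these contributes an inner product of two Poincar\'e series for $\Gamma_0(c_1)$. For squarefree $\n$ put
$$\cN_X(\n)=\frac{\#\PP^1(R/\n)}{X^2}\int_{\Gamma\backslash G}\sum_{\ell\in\PP^1(R/\n)}\Big|\sum_{\gamma\mapsto\ell}\Theta(\gamma g)\Big|^2dg.$$
Here $\Theta$ is built from $\varphi$ and $\alpha_X$, and $\gamma\in\Gamma_\infty\backslash\Gamma$ is mapped to the class of its bottom row. The rows in the class $\ell$ lie in a sublattice of index $|\n|$, so Lemma~\ref{ls} applies with $D=X/|\n|$. Cauchy--Schwarz, with $|\mathcal S|\ll D$ on the side of $\beta$, bounds the inner product by $O(\cN_X(c_1)^{1/2})$. Also $\cN_X(1)=\|P_\varphi\alpha_X\|^2$. It remains to compare $\cN_X(c_1)$ with $\cN_X(1)$.

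By Lemma~\ref{ls}, the differences $\cN_X(\p\n)-\cN_X(\n)$ for $\p\nmid\n$ are non-negative. If $X/|\n|\ge t^{C_0}$, then
\begin{equation}\label{step}
\sum_{t<|\p|\le2t,\ \p\nmid\n}\big(\cN_X(\p\n)-\cN_X(\n)\big)\ll\prod_{\p\mid\n}(1+|\p|^{-1}).
\end{equation}
Call a block in $(t,2t]$ \emph{ready} if $K$ times the norm of the product of the selected primes in earlier blocks is at least $t^{C_0}$. By Chernoff's inequality, all blocks (including $\cP$) are ready, outside an event whose probability tends to zero as $K$ and then $Z$ grow. On that event use the trivial bound.

Give each prime an independent uniform time in $[0,1]$. Remove the primes from $c_1$ block by block, starting with the smallest, and within a block in order of time. This writes $\cN_X(c_1)-\cN_X(1)$ as a telescoping sum.

Consider a block with selection probability $b'$, and let $\n_\sigma$ be what remains of $c_1$ at time $\sigma$ in that block. The expected contribution of the block, on the event that it is ready, is the expectation on that event of
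$$\frac{b'}{1-b'}\int_0^1\sum_{\p\nmid c_1}\big(\cN_{X(\p c_1)}(\p\n_\sigma)-\cN_{X(\p c_1)}(\n_\sigma)\big)\,d\sigma.$$
Here $\p$ runs over the block, and $X(\p c_1)$ is the value of $X$ attached to $\p c_1$. As $\p$ varies, it takes at most two values. The expectation of $\prod_{\p\mid c_1}(1+|\p|^{-1})$ is bounded, so \eqref{step} shows that the contribution is $O(b')$. The sum over all blocks is $O(t_0^{-3/4}+b)$, which is as small as we please.
\end{proof}

\section{Representations of dimension $n=2$}

For a unitary cuspidal $\pi$ for $\GL(2)/F$, unramified outside $S$, let $\lambda_\pi(m)$ be the coefficients of $L^S(\pi,s)$. For a unitary Hecke character $\chi$ unramified outside $S$, let $\lambda_\chi(m)$ be those of $\zeta_F^S(s)L^S(\chi,s)$.

\begin{df}
Let $X_i\to\infty$. Let $\alpha_i\in\ell^2(R)$ be a bounded sequence, with $\alpha_i$ supported where $m\asymp X_i$. Call the sequence \emph{null} if
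$$\sum_m\alpha_i(m)\lambda(m)|m|^{-1/2}U(m/X_i)\longrightarrow0$$
for all $U\in C_c^\infty(F_S^\times)$ and all $\lambda=\lambda_\pi$, and also for $\lambda=\lambda_\chi$, uniformly for $\chi$ and $U$ in compact sets.
\end{df}

\begin{lemma}\label{null}
There is a sequence $X_i\to\infty$ such that
$$\sum_m\alpha_i(m)a(m)|m|^{-1/2}\longrightarrow0$$
for every null sequence. The same holds along every subsequence of $(X_i)$.
\end{lemma}

\begin{proof}
Exhaust $F_S^\times$ by compact sets $\Omega_n$. Apply Lemma~\ref{Tsmall} with $\Omega_0=\Omega_n$ and $\epsilon=4^{-n}$. With the resulting $C$ and $\varphi$, let $D_n(X)\ge0$ be the maximum of
$$\Big|\sum_m\alpha(m)a(m)|m|^{-1/2}\Big|-C\sum_\varphi\|P_\varphi\alpha\|$$
over $\alpha$ supported in $X\Omega_n$ with $\|\alpha\|\le1$. Take for $\alpha_X$ a maximizer, rotated so that the first sum is non-negative. This gives $\EE D_n(X)\le4^{-n}$. A single choice of $t_0,K,Z$ serves for all $n\le i$. By Markov's inequality there is an $X_i\ge i$ with $D_n(X_i)\le10\cdot2^{-n}$ for all $n\le i$.

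It now suffices to show that $\|P_\varphi\alpha_i\|\to0$ for every $\varphi$ and every null sequence. The functions $P_\varphi\alpha_i$ have a fixed level, and they are bounded in $L^2$ together with all their derivatives. So, up to a uniformly small error, their spectral expansions involve only finitely many cusp forms, the constants, and a compact family of unitary Eisenstein series. These forms are spanned by restrictions of forms on $\GL(2)$ unramified outside $S$.

Unfolding the inner product of $P_\varphi\alpha_i$ with such a form gives a sum of the kind in the definition of a null sequence, up to a factor of absolute value one. The function $U$ comes from the Whittaker function at $S$. For an Eisenstein series there is a further factor $L^S(\chi,1)^{-1}$, which is bounded on compact sets of unitary $\chi$. The constants contribute nothing, because $\alpha_i(0)=0$. All these inner products therefore tend to zero uniformly.
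\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
By \cite{JL,La,Tu} we may assume that the representation is the $\varrho$ of \S\ref{setup}. Pass to a subsequence of $(X_i)$ along which
$$\sigma_\pi(U)=\lim_i\sum_ma(m)\overline{\lambda_\pi(m)}\,|m|^{-1}U(m/X_i)$$
exists for all $U$, and for one $\pi$ in each of the countably many twist classes.

The restriction of $\varrho$ to any quadratic extension is irreducible. So, by Brauer's theorem and the zero-free region for Hecke $L$-functions, these sums tend to zero when $\pi$ is dihedral. For the same reason they tend to zero, locally uniformly, when $\lambda_\pi$ is replaced by $\lambda_\chi$. If every $\sigma_\pi$ vanished, then $\overline{a(m)}|m|^{-1/2}U(m/X_i)$ would be null, and Lemma~\ref{null} would contradict \eqref{RS}. Hence $\sigma=\sigma_\pi$ is non-zero for some non-dihedral $\pi$. Write $\lambda=\lambda_\pi$.

Let $p$ be a prime element of $R$. Since $\pi$ has no self-twist, Rankin--Selberg theory gives the analogue of \eqref{RS} for $\lambda$, with a constant $\kappa>0$. It also gives the analogue with the sum restricted to $p\nmid m$, with a constant $\kappa_p>0$. Multiply each of
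$$\overline{\lambda(m)}\Big(1_{p\nmid m}-\frac{\kappa_p}\kappa\Big),\qquad
\overline{\lambda(m/p)}\,1_{p\Vert m}-\frac{\lambda(p)\kappa_p}{|p|\kappa}\,\overline{\lambda(m)}$$
by $|m|^{-1/2}U(m/X_i)$. Both sequences are null. Against a twist of $\pi$, the two main terms cancel. Against any other cusp form or an Eisenstein series, the relevant Rankin--Selberg $L$-functions have no pole.

Apply Lemma~\ref{null} to the first sequence. It shows that restricting the sum defining $\sigma$ to $p\nmid m$ multiplies the limit by $\kappa_p/\kappa$. The second sequence then gives
$$a(p)\,\sigma(U(p\,\cdot))=\lambda(p)\,\sigma(U).$$
By Cauchy--Schwarz, $|\sigma(U)|\ll\int|U|\,d^\times y$. So $\sigma$ is a non-zero element of $L^\infty(F_S^\times/R^\times)$ satisfying
$$a(p)\sigma(y/p)=\lambda(p)\sigma(y)\qquad\text{for all }p.$$
By Wiener's Tauberian theorem, the weak-$*$ closed span of its translates contains a unitary character $\mu$. Hence $a(p)=\lambda(p)\mu(p)$ for all $p$. The characters of $F_S^\times/R^\times$ are the Hecke characters unramified outside $S$. After twisting $\pi$, we therefore have $a(p)=\lambda(p)$ for all $p$.

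The same argument applies with $p^2$ in place of $p$ in the second sequence, and with the same $\mu$. It gives $a(p^2)=\lambda(p^2)$. So the Satake parameters of $\pi$ are the Frobenius eigenvalues of $\varrho$ at every place outside $S$.
\end{proof}

\section{Representations of dimension $n=4$ and $n=6$}

Let $L/F$ be as in Theorem~\ref{main}, and let $E$ be its quadratic subfield. By Tate's theorem, the map $G_E\to A_5\subset\PGL_2(\C)$ lifts to an Artin representation $\varrho$. By Theorem~\ref{two}, $\varrho$ corresponds to a cusp form $\pi$ for $\GL(2)/E$.

We argue as in \cite[\S3]{Ca}. On $G_E$, the tensor induction of $\varrho$ is the twist of $\rho_4$ by a character. This character is unique, so it is Galois invariant and extends to $G_F$. The tensor induction is therefore a twist of $\rho_4$. The Asai transfer of $\pi$ \cite[Theorem~D]{Ram} gives an isobaric $\pi_4$ matching $\rho_4$. The representation $\rho_6$ is induced from $\mathrm{Ad}\,\varrho$, so it is automorphic by \cite{GJ,AC}. In both cases the Rankin--Selberg square has a simple pole at $s=1$, so the automorphic representation is cuspidal~\cite{JS}.

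\section{Representations of dimension $n=5$}

The restriction of $\rho_5$ to $G_E$ is $\Sym^4\varrho\otimes\det\varrho^{-2}$. By \cite{Kim,JS} it corresponds to a Galois invariant cusp form, and by \cite{AC} this has two descents to $F$. Since $5$ is odd, exactly one of them has trivial central character. Call it $\varpi$; by uniqueness it is self-dual.

Let $S$ now contain the archimedean places of $F$ and those at which $L$ or $\varpi$ or $\pi_4$ ramifies, together with any at which $\pi_4$ does not match $\rho_4$. For $v\notin S$, let $t_v$ be the Satake parameter of $\varpi$, let $g_v\in S_5$ be a Frobenius element, and let $q_v$ be the norm of $v$. Let $\Sigma$ be the set of $v\notin S$ at which $t_v$ is not conjugate to $\rho_5(g_v)$. To finish the proof of Theorem~\ref{main}, we need only the following lemma.

\begin{lemma}
The set $\Sigma$ is finite.
\end{lemma}

\begin{proof}
Every $v\in\Sigma$ is inert in $E$, and $t_v^2$ is conjugate to $\rho_5(g_v^2)$. Put
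$$M(s)=\frac{L^S(\varpi\times\varpi,s)^2\,L^S(\varpi\times\pi_4,s)}{L^S(\rho_5\otimes\rho_5,s)^2\,L^S(\rho_5\otimes\rho_4,s)}.$$
Then
\begin{equation}\label{logM}
\log M(s)=\sum_{v\in\Sigma}\ \sum_{k\ \mathrm{odd}}\frac{\phi(t_v^k,g_v^k)}{k\,q_v^{ks}}.
\end{equation}
By Lemma~\ref{table}, all the coefficients are non-negative, and those with $k=1$ are positive.

The function $M$ is meromorphic of finite order \cite{GS}. Its numerator is holomorphic for real $s>1/2$, apart from a double pole at $s=1$ which the denominator shares. By (H), the denominator has no real zero with $s>1/2$. Landau's theorem shows that the Dirichlet series for $M$, and hence \eqref{logM}, converges for $\Re(s)>1/2$. So $M$ has neither zeros nor poles there.

By the functional equations, the zeros and poles with $\Re(s)<1/2$ come from the local factors at $S$. Apart from finitely many points, they form finitely many vertical arithmetic progressions and finitely many sequences of poles of gamma functions.

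On the critical line, the order of the pole at $1/2+i\gamma$ is
$$m(\gamma)=\lim_{x\downarrow0}\frac{\log|M(1/2+x+i\gamma)|}{\log(1/x)}.$$
By \eqref{logM}, this is a pointwise limit of positive definite functions of $\gamma$. Thus $m$ is the Fourier transform of a measure on the Bohr compactification of $\R$, and it takes finitely many integer values. By Cohen's idempotent theorem~\cite{Co}, each level set of $m$ lies in the Boolean algebra generated by the cosets of the subgroups of $\R$. A set in this algebra without accumulation points is, up to a finite set, a finite union of arithmetic progressions \cite{Rs}. Hence $m$ is a finite integral combination of indicator functions of arithmetic progressions and of points.

Hadamard's theorem now gives
$$M(s)=e^{P(s)}M_0(s)\prod_{j=1}^J\big(1-z_je^{-\lambda_js}\big)^{n_j}.$$
Here $P$ is a polynomial, $\lambda_j>0$, and $M_0$ is a rational function times a quotient of products of gamma functions. Take a high derivative of the logarithm, on a vertical line far to the right. The first two factors contribute a function that tends to zero at infinity, while everything else is almost periodic. So that contribution vanishes, and every frequency in \eqref{logM} is a multiple of some $\lambda_j$. The logarithms of distinct rational primes are incommensurable. Therefore the places of $\Sigma$ lie above at most $J$ rational primes.
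\end{proof}

\section{An Example}

Let $F=\Q(\theta)$ with $\theta^3=2$, a field that is neither totally real nor CM. Let $L$ be the splitting field of $x^5-x-\theta$ over $F$. Modulo the prime $(5,\theta-3)$ this is an irreducible Artin--Schreier polynomial, so $\Gal(L/F)$ contains a $5$-cycle.

The discriminant is $2(3125\,\theta-128)$, and the odd part of its norm is $30516529549$. This number is prime to $5$ and lies strictly between $174689^2$ and $174690^2$. So some prime not dividing $10$ divides the discriminant to an odd power. Modulo that prime, the only multiple root is the double root $-5\theta/4$, and so inertia is generated by a transposition. Hence $\Gal(L/F)=S_5$. Under (H), Theorem~\ref{main} shows that all seven of its irreducible representations are modular.

\end{document}
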